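\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\Ga{\Gamma}
\newcommand\La{\Lambda}
\newcommand\Si{\Sigma}
\newcommand\si{\sigma}
\newcommand\eps{\varepsilon}
\newcommand\LL{\mathcal L}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Hyperbolic groups without $\ell^p$-cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we construct for every compact interval $I\subset(1,\infty)$ a torsion-free hyperbolic group whose unreduced $\ell^p$-cohomology vanishes in all degrees for all $p$ in $I$. It is the fundamental group of a compact nonpositively curved cube complex of dimension three. As an application, the zero-in-the-spectrum conjecture, stated without Poincar\'e duality, fails for a linear hyperbolic group, although such a group satisfies the Baum-Connes conjecture with coefficients and the persistence approximation property.
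\end{abstract}
\maketitle

\begin{flushleft}{\it Keywords: Zero-in-the-spectrum Conjecture, Hyperbolic Groups, $\ell^p$-cohomology, Cube Complexes, Baum-Connes Conjecture}

\medskip

{\it 2020 Mathematics Subject Classification: 20F67, 20J06, 46L80, 58J50}
\end{flushleft}

\tableofcontents

\section{Introduction}

The zero-in-the-spectrum conjecture was formulated by Gromov \cite{g1,g2}. It asserts that on the universal cover of a closed aspherical manifold, the Laplacian on square integrable forms is non-invertible in at least one degree. Like the Novikov conjecture, it is a standard geometric consequence of the Baum-Connes conjecture and of its coarse version \cite{lott,y1}. It only involves the fundamental group $\Ga$: it says that the unreduced $\ell^2$-cohomology of $\Ga$ is non-zero. In this form it makes sense for every exponent $p$, and for every group with a finite classifying space. For torsion-free groups, this is also the finiteness condition under which Oyono-Oyono and Yu \cite{oy} derive the persistence approximation property from the Baum-Connes conjecture with coefficients. Farber and Weinberger \cite{fw} showed that asphericity cannot be dropped from the conjecture (see also \cite{hrs}). Sauer and Thumann \cite{st} proved that Thompson's group $V$, which has infinite cohomological dimension, has no $\ell^2$-cohomology. The case of finite classifying spaces was raised by L\"uck \cite[Remark 12.4]{luck} and is recorded as open in \cite[Question 4.19]{bggs}.

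\medskip

Our purpose is to settle the problem for hyperbolic groups, and for all exponents. This is the class in which one would most expect non-vanishing. Hyperbolic groups satisfy the Baum-Connes conjecture with coefficients \cite{laff}. For large $p$, they act properly on $\ell^p$-spaces \cite{y2}, and the non-elementary ones have non-zero $\ell^p$-cohomology in degree one \cite{bp}. We prove nevertheless (theorem \ref{thm-main}) that {\it for every compact interval $I\subset(1,\infty)$ there is a compact nonpositively curved cube complex of dimension $3$ whose fundamental group is hyperbolic and has no $\ell^p$-cohomology, in any degree, for any $p$ in $I$.} By the result of \cite{bp} just quoted, $I$ cannot be taken unbounded. The groups are linear, and their chain complexes are contractible over the reduced $C^*$-algebra. Hence negative curvature, linearity and the Baum-Connes conjecture, even taken together, cannot replace Poincar\'e duality in Gromov's conjecture. We do not settle the conjecture for closed aspherical manifolds, where it is known to hold for hyperbolic fundamental groups.

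\medskip

The proof has two parts. We first push chains down along a height function, as in Bestvina-Brady Morse theory \cite{bb}. Our descending links are homotopy equivalent to wedges of Moore spaces. In such a link, a cycle is filled by $m$ sheets, each with coefficient $1/m$, so that pushing down contracts $\ell^p$-norms. Since the sheets are joined at branch points, they create no new rational cycle. This idea goes back to Pontryagin's surfaces, and links with torsion were used in \cite{bm,dran,aos} to separate rational from integral invariants. It produces an infinite complex with no group acting on it. The second part folds this complex onto a compact nonpositively curved one without changing the descending links. The closest earlier work is Zielonka's theorem on asynchronous automata \cite{ziel}, together with the passage from Petri nets to cube complexes due to Chalopin and Chepoi \cite{cc}. The complex obtained in that way has additional vertices, whose descending links are not under control. We borrow from \cite{cmz} the idea of storing information at the last occurrence of each letter, and we show that in our situation no additional vertex is needed.

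\medskip

Section \ref{sec-survey} collects background material. In section \ref{sec-fillings}, we construct the descending links. In section \ref{sec-quotients}, we prove the folding theorem, which is valid in every dimension. In section \ref{sec-cone}, we build the infinite complex to which it is applied. In section \ref{sec-applications}, we prove the main theorem and give its consequences for the zero-in-the-spectrum conjecture.

\section{Survey on $\ell^p$-cohomology and traces}\label{sec-survey}

This section fixes the notation and recalls the results that we need. The exponent conjugate to $p$ is denoted by $p'$.

\subsection{$\ell^p$-cohomology and rapid decay}

Let $Y$ be a finite aspherical complex with fundamental group $\Ga$ and universal cover $X$. We write $C_*(X)$ for the cellular chain complex with complex coefficients and $\ell^pC_*(X)$ for its $\ell^p$-completion. The {\bf $\ell^p$-homology} of $\Ga$ is the homology of $\ell^pC_*(X)$. Its {\bf $\ell^p$-cohomology} is the cohomology of the complex of $p$-summable cochains, which is the dual of $\ell^{p'}C_*(X)$. Both are unreduced, i.e.\ we do not take closures of images. For $p=2$, their vanishing in all degrees is equivalent to the invertibility of all the Laplacians $\partial\partial^*+\partial^*\partial$.

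Once a lift of each cell of $Y$ is chosen, a $\Ga$-equivariant endomorphism of $C_*(X)$ is a finite matrix over $\C[\Ga]$. We shall estimate such matrices by the rapid decay property, in the $\ell^p$ form considered in \cite{ly}. A unitary representation $\pi$ is called {\bf $\ell^r$-integrable} if $\gamma\mapsto\langle\pi(\gamma)\xi,\xi\rangle$ lies in $\ell^r(\Ga)$ for a dense set of vectors $\xi$.

\begin{proposition}\label{prop-rd}
Let $\Ga$ be a hyperbolic group and let $1<p_0\le2$. There is a polynomial $Q$ with the following property. If $f\in\C[\Ga]$ is supported in the ball of radius $R$, then $Q(R)\|f\|_{p_0}$ bounds
\begin{enumerate}
\item the norm of left or right convolution by $f$ on $\ell^p(\Ga)$, for $p_0\le p\le p_0'$;
\item the norm of $\pi(f)$, for every $\ell^{p_0'}$-integrable unitary representation $\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The inequality $\|f*\xi\|_p\le Q(R)\|f\|_p\|\xi\|_p$ holds for $p=2$ by the theorem of Jolissaint and de la Harpe \cite{jol,dlh}, and trivially for $p=1$. Bilinear interpolation gives it for $p=p_0$. Taking adjoints and interpolating again proves (1) for left convolution, and inversion in $\Ga$ gives right convolution.

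Set $c=Q(R)\|f\|_{p_0}$. By (1), we have $\|(f^**f)^{*n}\|_{p_0}\le c^{2n}$. H\"older's inequality then gives $\langle\pi(f^**f)^n\xi,\xi\rangle\le C_\xi\, c^{2n}$ for a dense set of vectors $\xi$. Their spectral measures for $\pi(f^**f)$ are thus supported in $[0,c^2]$, which proves (2).
\end{proof}

\subsection{Traces}

Let $\Si$ be a finite simplicial graph. Its vertices are called {\bf letters}, and $a\sim b$ means that $a$ and $b$ are adjacent (so that $a\not\sim a$). Let $M(\Si)$ be the monoid generated by the letters, with relations $ab=ba$ for $a\sim b$. It is cancellative, and its elements are called (Mazurkiewicz) {\bf traces}. We write $|t|$ for the length of a trace. A clique of $\Si$ is identified with the product of its letters. We write $v\perp w$ if every letter of $v$ is adjacent to every letter of $w$. The following facts are standard \cite{dr}.

\begin{itemize}
\item The occurrences of letters in a trace $t$ are called its {\bf events}. They form a poset. The order is generated by declaring that an occurrence is below any later occurrence of a non-adjacent letter, in any word representing $t$.
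\item The prefixes of $t$ are the downward closed sets of events. Two prefixes with intersection $u$ have the form $uv$ and $uw$ with $v\perp w$, and their union is $uvw$. We call them {\bf nested} if one contains the other.
\item The letters of the maximal events of $t$ form a clique $\max(t)$. For $\si\subset\max(t)$, removing the corresponding events gives a prefix $t\si^{-1}$. We have $\max(te)=\{e\}\cup\{a\in\max(t);\ a\sim e\}$.
\item The {\bf past} of an event is the prefix formed by the events strictly below it. For a letter $x$, let $b(t,x)$ be the past of the last occurrence of $x$ in $tx$. This is the smallest prefix $b$ of $t$ such that $t=bw$ with $w\perp x$. In particular, $b(t,x)=t$ if and only if $x$ is adjacent to no letter of $\max(t)$.
\end{itemize}

For cube complexes we refer to \cite{bh,sag}. A finite cube complex is nonpositively curved when all its vertex links are flag simplicial complexes. Its universal cover is then CAT(0), hence contractible.

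\section{Rational fillings of graphs}\label{sec-fillings}

The aim of this section is to embed a graph in a rationally acyclic $2$-complex in which its cycles have very small fillings. We fix an integer $m\ge2$.

\begin{definition}
A simplicial graph is admissible if it is connected, has at least one edge, has no cycle of length $3$ or $4$, has degrees at most $2m$ and has at most $24m^2$ vertices.
\end{definition}

Let $(b_j)_{j\in\Z/n}$ be a closed walk in a graph. Attaching a {\bf cap} along this walk means adding new vertices $y_j,z_j$ for $j\in\Z/n$, a new vertex $\omega$, and the $5n$ triangles
$$b_jb_{j+1}y_j,\qquad b_{j+1}y_jy_{j+1},\qquad y_jy_{j+1}z_j,\qquad y_{j+1}z_jz_{j+1},\qquad z_jz_{j+1}\omega.$$
Topologically, this attaches a disc along the walk.

Let $\La$ be an admissible graph. Orient its edges and choose a spanning tree. Take disjoint copies $\La^1,\ldots,\La^m$ of $\La$, and join each vertex $x$ of $\La$ to its copy $x^i$ by a path $\gamma_x^i$ of length $2$. The resulting graph $B$ has no cycle of length $3$ or $4$. For an edge $\eps$ of $\La$ from $x$ to $y$, consider the hexagon
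$$c^i_\eps=\eps\cdot\gamma^i_y\cdot(\eps^i)^{-1}\cdot(\gamma^i_x)^{-1},$$
based at $x$. The complex $\LL(\La)$ is obtained from $B$ by attaching
\begin{itemize}
\item a cone on each $\La^i$, with apex $o^i$;
\item a cap along each $c^i_\eps$, when $\eps$ is in the spanning tree;
\item a single cap along $c^1_\eps c^2_\eps\cdots c^m_\eps$, when $\eps$ is not in the spanning tree.
\end{itemize}

\begin{lemma}\label{lem-comb}
Let $\La$ be an admissible graph.
\begin{enumerate}
\item $\LL(\La)$ is a $2$-dimensional flag complex with no induced $4$-cycle.
\item $\La$ is a full subcomplex, and the neighbours in $\La$ of a vertex outside $\La$ are pairwise adjacent.
\item Every edge lies in at least one and at most $2m$ triangles. Every edge of $\La$ lies in exactly $m$ triangles.
\item All vertex links are connected. The link of $o^i$ is isomorphic to $\La$, and every other vertex link has at most $8m^2$ vertices.
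\end{enumerate}
\end{lemma}

\begin{proof}
Point (2) is clear. The edges of $\gamma^i_x$ and the edge $o^ix^i$ lie in $\deg x$ triangles, the edges of $\La$ lie in $m$ triangles, and all other edges lie in two. This proves (3).

The link of a vertex $x$ of $\La$ is the complete bipartite graph $K_{\deg x,m}$ with each edge cut in three. It has at most $3m+4m^2$ vertices. The links of $x^i$ and of the midpoint of $\gamma^i_x$ consist of $\deg x$ arcs of length at most $4$ with common endpoints. The link of an interior vertex of a cap is a cycle of length at most $6m$. This proves (4).

For (1), call a vertex $v$ of a complex removable if its link is a full subcomplex which is a graph without $3$-cycles, and if for every vertex outside the closed star of $v$, its neighbours in that link are pairwise adjacent. Such a vertex lies on no induced $4$-cycle, and every clique containing it is a simplex. The vertices $o^i$ and $\omega$ are removable. Once they are deleted, each $z_j$ is removable, with link the path $z_{j-1},y_j,y_{j+1},z_{j+1}$. Once the $z_j$ are deleted, each $y_j$ is removable, with link the path $y_{j-1},b_j,b_{j+1},y_{j+1}$. Here we use that $B$ has no $3$-cycle and that four consecutive vertices of an attaching walk are distinct. What remains is $B$, which has no cycle of length $3$ or $4$.
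\end{proof}

Let $(\widetilde C_*(L),d)$ be the augmented simplicial chain complex of a complex $L$. It has a basis of oriented simplices, the empty simplex included, and we use the corresponding $\ell^p$-norms.

\begin{lemma}\label{lem-contraction}
Let $\La$ be an admissible graph. There is a linear map $h$ of degree one on $\widetilde C_*(\LL(\La))$ such that $dh+hd=1$ and
$$\|hc\|_p\le\frac{(31m)^{1/p}}m\,\|c\|_p$$
for every $c$ in $\widetilde C_*(\La)$ and every $p\ge1$.
\end{lemma}

\begin{proof}
Delete from $\LL(\La)$ the edges of $\La$ outside the spanning tree, together with their caps. What remains is a union of $m$ contractible complexes meeting along the tree, so it is contractible. Collapsing it shows that $\LL(\La)$ is homotopy equivalent to a wedge of circles, each with a disc attached by a map of degree $m$. Hence $\widetilde C_*(\LL(\La))$ is acyclic over $\C$.

For an edge $\eps$ of $\La$ from $x$ to $y$, let $D_\eps$ be the sum of the $30m$ triangles of its cap or caps, oriented so that $dD_\eps=\sum_ic^i_\eps$. Set
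\begin{align*}
h(\emptyset)&=\frac1m\sum_i o^i,\\
h(x)&=\frac1m\sum_i\big([o^i,x^i]-\gamma^i_x\big),\\
h(\eps)&=\frac1m\Big(D_\eps+\sum_i[o^i,x^i,y^i]\Big).
\end{align*}
Then $dh(\emptyset)=\emptyset$, $dh(x)=x-h(\emptyset)$ and $dh(\eps)=\eps-h(y)+h(x)$. The images of distinct simplices of $\La$ have disjoint supports. Each has at most $31m$ non-zero coefficients, all equal to $\pm1/m$. This gives the estimate. We extend $h$ to the other simplices $\si$ by induction on the dimension, taking for $h(\si)$ any chain whose boundary is the cycle $\si-h(d\si)$.
\end{proof}

\section{Compact quotients of cones}\label{sec-quotients}

In this section, we show that certain infinite sets of traces fold onto compact nonpositively curved cube complexes, with the same descending links.

\subsection{Cones}

\begin{definition}
A cone over $\Si$ is a non-empty prefix-closed subset $T$ of $M(\Si)$ such that $tab\in T$ whenever $ta\in T$, $tb\in T$ and $a\sim b$. It is
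\begin{itemize}
\item regular if there are only finitely many sets $t^{-1}T=\{w;\ tw\in T\}$;
\item ordered if in every $t\in T$, the pasts of any two events are nested.
\end{itemize}
\end{definition}

For $t$ in a cone $T$, let $E(t)$ be the set of letters $e$ such that $te\in T$. Let $L(t)$ be the flag complex on the subgraph of $\Si$ induced by $E(t)$. The definition of a cone gives
\begin{equation}\label{equ-diamond}
\text{if }te\in T\text{ and }x\sim e,\text{ then }\quad x\in E(t)\iff x\in E(te).
\end{equation}
In the rest of this section, $T$ is a regular ordered cone.

\subsection{States}

For a trace $t$, let $O(t)$ be the following finite datum. It consists of the last two occurrences of each letter, as far as they exist, indexed by their letter and their rank, together with two relations on them: the order of $t$, and the inclusion of pasts. Let $O_1(t)$ be its restriction to the last occurrences. Note that $O_1(t)$ determines $\max(t)$.

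Call $t$ and $t'$ in $T$ equivalent if $t^{-1}T=t'^{-1}T$ and if $O(tw)=O(t'w)$ for every $w$ in this set. Let $s(t)$ be the class of $t$. It determines $E(t)$ and $O(t)$, and the class $s(t)w:=s(tw)$ is well defined.

There are finitely many classes. Indeed, the order between two positions of a word is the transitive closure of a first order relation. So for each value of $O$, the set of words with this value is definable in monadic second order logic. By B\"uchi's theorem \cite{buchi}, it is recognized by a finite automaton. Hence there are finitely many functions $w\mapsto O(tw)$, and $T$ is regular.

For a letter $a$ occurring in $t$, let $\beta_a(t)$ be the past of its last occurrence and set $\tau_a(t)=s(\beta_a(t))$. If $a$ does not occur, set $\tau_a(t)=*$. The {\bf state} of $t$ is
$$q(t)=\big(s(t),(\tau_a(t))_{a\in\Si}\big).$$
There are finitely many states. For $q=q(t)$, we also write $E(q)$, $L(q)$, $\max(q)$ and $\tau_a(q)$.

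If $t\neq1$, then $t\max(t)^{-1}$ is the union of the pasts of the maximal events of $t$. As $T$ is ordered, it is the largest of these pasts. Therefore
\begin{equation}\label{equ-recover}
s(t)=\tau_f(t)\max(t),\quad\text{where }f\in\max(t)\text{ has the largest }\beta_f(t).
\end{equation}

\begin{lemma}\label{lem-forward}
Let $te\in T$. Then $\tau_a(te)=\tau_a(t)$ for $a\ne e$, and $\tau_e(te)$ depends only on $e$, on $O_1(t)$ and on the $\tau_f(t)$ with $f\not\sim e$. In particular, $q(t)e:=q(te)$ is well defined.
\end{lemma}

\begin{proof}
The first assertion is clear. We have $\tau_e(te)=s(b)$ with $b=b(t,e)$. The maximal events of $b$ are the maximal elements among the last occurrences in $t$ of the letters not adjacent to $e$. So $O_1(t)$ determines $\max(b)$, and in particular whether $b=1$. If $b\neq1$, it also determines a letter $f\in\max(b)$ with largest past. By (\ref{equ-recover}), we have $s(b)=\tau_f(t)\max(b)$.
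\end{proof}

\begin{lemma}\label{lem-backward}
Let $\alpha$ be a clique with $t\alpha\in T$. Then $O_1(t)$ is determined by $q(t\alpha)$ and $\alpha$. The state $q(t)$ is determined by $q(t\alpha)$, $\alpha$ and $(\tau_a(t))_{a\in\alpha}$.
\end{lemma}

\begin{proof}
The last occurrences in $t$ are among the last two occurrences in $t\alpha$, which gives the first assertion. For $a\notin\alpha$, we have $\tau_a(t)=\tau_a(t\alpha)$. So all the $\tau_a(t)$ are known, and (\ref{equ-recover}) gives $s(t)$.
\end{proof}

\subsection{The folding theorem}

Let $Y_T$ be the following finite cube complex. Its vertices are the states. For each state $q$ and each simplex $\si$ of $L(q)$, it has a cube $(q,\si)$, a copy of $[0,1]^\si$. For $e\in\si$, the two facets transverse to the direction $e$ are attached to $(q,\si\setminus e)$ and to $(qe,\si\setminus e)$. This makes sense by (\ref{equ-diamond}) and lemma \ref{lem-forward}. We say that the edge $(q,e)$ {\bf descends} from $q$ to $qe$. The complex $Y_T$ is connected, and parallel edges of a square descend in the same direction.

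\begin{theorem}\label{thm-folding}
Let $T$ be a regular ordered cone.
\begin{enumerate}
\item The complex $Y_T$ is nonpositively curved.
\item Let $v$ be a vertex of its universal cover above $q(t)$. For $w\in t^{-1}T$, let $vw$ be the endpoint of the descending path from $v$ which reads $w$. Then $w\mapsto vw$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a state $r$. The link of $r$ has descending vertices, which are the letters of $E(r)$, and ascending vertices, which are the edges $(q,a)$ with $qa=r$. By lemma \ref{lem-backward}, such an edge is determined by its label $(a,\tau_a(q))$.

A corner at $r$ of a cube $(q,\si)$ is given by a subset $\alpha$ of $\si$ with $q\alpha=r$. Its vertices are the letters of $\si\setminus\alpha$ and the ascending vertices with labels $(a,\tau_a(q))$, $a\in\alpha$. They are distinct, and they determine the corner by lemma \ref{lem-backward}. So the link is a simplicial complex.

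By (\ref{equ-diamond}), an ascending simplex with set of letters $\alpha$ and a set $\alpha'$ of descending vertices span a simplex if and only if the letters of $\alpha$ and $\alpha'$ are pairwise adjacent. To see that the link is flag, it thus suffices to consider pairwise adjacent ascending vertices $(a,\xi_a)$, $a\in\alpha$. Here $\alpha\subset\max(r)$, and we must find $t$ such that
\begin{equation}\label{equ-goal}
q(t\alpha)=r\quad\text{and}\quad\tau_a(t)=\xi_a\text{ for all }a\in\alpha.
\end{equation}
We argue by induction on $|\alpha|$, and may assume $|\alpha|\ge3$.

By lemma \ref{lem-backward}, all traces $t$ with $q(t\alpha)=r$ have the same $O_1(t)$. They therefore define the same total preorder on letters: $d\preceq d'$ if $\beta_d(t)\subset\beta_{d'}(t)$, the letters that do not occur being placed strictly below the others. Choose distinct letters $a,b,c$ in $\alpha$, with $a$ minimal and $c$ maximal in $\alpha$. Apply the induction hypothesis to $\alpha\setminus c$, and remove the last occurrence of $c$, which is a maximal event since $c\in\max(r)$. We get $t'$ with $q(t'\alpha)=r$ and $\tau_d(t')=\xi_d$ for $d\in\alpha\setminus c$. In the same way, we get $t''$ with $q(t''\alpha)=r$ and $\tau_d(t'')=\xi_d$ for $d\in\alpha\setminus a$.

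If $b\preceq a$, then $\tau_a$ and $\tau_b$ agree on $t'$ and on $t''$. Hence $\tau_a(t'')=\xi_b=\xi_a$, and $t''$ satisfies (\ref{equ-goal}). Assume now that $a\prec b$. Set $u'=\beta_b(t')$ and $u''=\beta_b(t'')$, and write $t''=u''w$. Since $s(u')=\xi_b=s(u'')$, the trace
$$t=u'w$$
lies in $T$, and $s(t)=s(t'')$. We claim that
\begin{equation}\label{equ-splice}
\tau_d(t)=\tau_d(t'')\ \text{ if }d\succeq b,\qquad\tau_d(t)=\tau_d(t')\ \text{ if }d\prec b.
\end{equation}
There are three cases, and $O_1(t')=O_1(t'')$ tells which one occurs.
\begin{itemize}
\item Suppose $d\succeq b$. Then $w=w_1dw_2$, where $\beta_d(t'')=u''w_1$ and $d$ does not occur in $w_2$. The letter $d$ is adjacent to no letter of $\max(u''w_1)=\max(u'w_1)$. Hence $\beta_d(t)=u'w_1$, and $s(u'w_1)=s(u''w_1)$.
\item Suppose that $d$ does not occur, or that its last occurrence is below that of $b$. Then $d$ occurs neither in $w$ nor in $t'$ outside $u'$. So $\tau_d(t)=\tau_d(u')=\tau_d(t')$.
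\item In the remaining case, the last occurrence of $d$ in $t'$ is outside $u'$ but its past is inside $u'$, so that $\beta_d(t')=b(u',d)$. The same holds in $t''$, so $w=dw_2$ where $d$ does not occur in $w_2$. Hence $\beta_d(t)=b(u',d)$ as well.
\end{itemize}
This proves (\ref{equ-splice}). Since $a\prec b\preceq c$, we get $\tau_d(t)=\xi_d$ for $d\in\alpha$, and $\tau_d(t)=\tau_d(r)$ for $d\notin\alpha$.

We have $s(t\alpha)=s(t''\alpha)$, so it only remains to check that $\tau_d(t\alpha)=\tau_d(r)$ for $d\in\alpha$. By lemma \ref{lem-forward}, the value $\tau_d(t\alpha)=\tau_d(td)$ depends only on $O_1(t)$, on $\tau_d(t)$ and on the $\tau_f(t)$ with $f\notin\alpha$. These agree with the data of $t'$ if $d\ne c$, and with those of $t''$ if $d=c$. This proves (\ref{equ-goal}) and point (1).

The universal cover carries a height function which drops by one along each descending edge. So descending paths are combinatorial geodesics. In a CAT(0) cube complex, two combinatorial geodesics with the same endpoints differ by a sequence of moves, each replacing two consecutive sides of a square by the other two \cite{sag}. On a descending path, such a move replaces $ab$ by $ba$ with $a\sim b$. This proves (2).
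\end{proof}

\section{A cone with contracting links}\label{sec-cone}

We now build a regular ordered cone whose complexes $L(t)$ are those of section \ref{sec-fillings}. Call a letter $x$ of $E(t)$ {\bf new} if $b(t,x)=t$, and {\bf old} otherwise. Thus $x$ is old when it is adjacent to some letter of $\max(t)$. Let $\La(t)$ be the full subcomplex of $L(t)$ on the old letters. By (\ref{equ-diamond}), it is imposed by the proper prefixes of $t$, while the new letters are at our disposal.

\begin{proposition}\label{prop-cone}
For every $m\ge2$, there exist a finite graph $\Si$ and a regular ordered cone $T$ over $\Si$ with the following properties. The complex $L(1)$ is a triangle. For $t\ne1$, the complex $\La(t)$ is an admissible graph, and the pair $(L(t),\La(t))$ is isomorphic to $(\LL(\La(t)),\La(t))$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The alphabet}

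Letters must be reused, and they must carry enough information to prevent unwanted adjacencies. Let $k$ bound the number of vertices of $\LL(\La)$ for all admissible $\La$, and set $N=28(k+1)(k+3)+k$.

A {\bf name} is a pair $(n,P)$, where $n\in\{1,\ldots,N\}$ and $P$ is a subset of $\{1,\ldots,N\}$ with at most three elements. A set of names is {\bf coherent} if $n\notin P'$ for any two of its elements $(n,P)$ and $(n',P')$, possibly equal. A letter $x$ of $\Si$ consists of a name $\nu(x)=(n(x),P(x))$ and of a set $S(x)$ of at most $k$ other names, such that $S(x)\cup\{\nu(x)\}$ is coherent. At most $4(k+1)$ integers appear in a letter. We set
$$x\sim y\iff\nu(x)\in S(y)\ \text{ or }\ \nu(y)\in S(x).$$

\subsection{The inductive construction}

We define $E(t)$ by induction on $|t|$. The traces of length $j+1$ in $T$ are by definition the $te$ with $t\in T$, $|t|=j$ and $e\in E(t)$. We maintain the following conditions.
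\begin{enumerate}
\item[(a)] If $t=ue$ and $x\sim e$, then $x\in E(t)$ if and only if $x\in E(u)$.
\item[(b)] $L(t)$ and $\La(t)$ are as in proposition \ref{prop-cone}.
\item[(c)] The map $\nu$ is injective on $E(t)$ and has coherent image.
\item[(d)] If $z\in E(t)$ is new, then $P(z)=n(\max(t))$, and $S(z)$ is the set of names of the neighbours of $z$ in $L(t)$. The integers $n(z)$, for $z$ new, are distinct. They appear in no letter of $\max(u)\cup E(u)$, for any $u=t\si^{-1}$ with $\emptyset\ne\si\subset\max(t)$.
\item[(e)] If $x,y\in E(t)$ are adjacent, then $b(t,x)$ and $b(t,y)$ are nested.
\end{enumerate}
Condition (a) ensures at each stage that $T$ is prefix-closed and that $E(t)=\{e;\ te\in T\}$. Indeed, suppose $te=t'e'$ with $t\in T$, $e\in E(t)$ and $e'\neq e$. Then $e\sim e'$, $t=ue'$ and $t'=ue$ for some $u$. By (a), we get $e\in E(u)$, so $t'\in T$, and then $e'\in E(t')$. Condition (a) also shows that $T$ is a cone.

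Let $E(1)$ consist of three letters with names $(1,\emptyset)$, $(2,\emptyset)$ and $(3,\emptyset)$, each having the other two names as its set $S$.

Let now $t\ne1$ be in $T$, and assume the conditions for all shorter traces. Since $\max(t)$ is a simplex of $L(t\max(t)^{-1})$, it has at most three elements. For $e\in\max(t)$, let $\La_e$ be the link of $e$ in $L(te^{-1})$. Let $\La$ be the subgraph of $\Si$ induced by the vertices of all the $\La_e$. For $x$ in $\La$, the prefix $b_x=b(t,x)$ is proper. By (a), we have $x\in E(u)$ whenever $b_x\subset u\subsetneq t$, and $x$ is new in $E(b_x)$.

\begin{lemma}\label{lem-names}
The map $\nu$ is injective on the vertices of $\La$ and has coherent image. If $x$ and $y$ are adjacent in $\La$, then $b_x$ and $b_y$ are nested. Moreover, $n(x)\ne n(e)$ for $x$ in $\La$ and $e$ in $\max(t)$.
\end{lemma}

\begin{proof}
Let $x$ and $y$ be vertices of $\La$. If $b_x\subset b_y$, then both lie in $E(b_y)$ and (c) applies to them. Suppose that $b_x$ and $b_y$ are not nested. Write $b_x=uv$ and $b_y=uw$, where $u=b_x\cap b_y$. Then $v$ and $w$ are non-trivial, $v\perp w$ and $x\perp w$.

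Let $c\in\max(w)$ and write $w=w'c$. The letters $x$ and $c$ are adjacent and lie in $E(uvw')$. By (e), the past of $c$ and $uv$ are nested. This past is contained in $uw'$, hence in $u$. So every maximal event of $w$ is also minimal in $w$. Thus $w$ is a clique contained in $E(u)$, and also in $E(uv)$ by (a). Symmetrically, $v$ is a clique.

Any $c$ in $w$ is now a neighbour of $x$ in $L(b_x)$ and belongs to $\max(b_y)$. By (d), we have $\nu(c)\in S(x)$ and $n(c)\in P(y)$. Since $S(x)\cup\{\nu(x)\}$ is coherent, it does not contain $\nu(y)$. By symmetry, we conclude that $\nu(x)\neq\nu(y)$ and $x\not\sim y$. Furthermore, $\max(b_y)\subset\max(u)\cup E(u)$ and $u=b_xv^{-1}$, so (d) gives $n(x)\notin P(y)$. This proves the first two assertions.

Let $e\in\max(t)$. If $x\not\sim e$, then $e\in\max(b_x)$, so $n(e)\in P(x)$, whereas $n(x)\notin P(x)$. If $x\sim e$, then both letters lie in $E(te^{-1})$, where their pasts are nested. Both lie in $E(b)$ for the larger past $b$, and one of them is new there. So $n(x)\ne n(e)$ by (d).
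\end{proof}

\begin{lemma}
The graph $\La$ is admissible.
\end{lemma}

\begin{proof}
The prefixes $b_x$ of the vertices of a clique of $\La$ are nested. Choose a maximal event of $t$ outside the largest of them. Its letter $e$ is adjacent to the whole clique, which therefore lies in $\La_e$. Hence $\La$ is the union of the graphs $\La_e$, and it has no $3$-cycle.

Suppose that $x_1x_2x_3x_4$ is a $4$-cycle, necessarily induced. If the $b_{x_i}$ have a largest element $b$, then the cycle lies in $L(b)$, contrary to lemma \ref{lem-comb}(1). Otherwise they have two maximal elements, at opposite vertices, say $x_2$ and $x_4$. Then $b_{x_1}$ and $b_{x_3}$ are strictly contained in $b_{x_2}$. So the new vertex $x_2$ of $L(b_{x_2})$ has two non-adjacent old neighbours, contrary to lemma \ref{lem-comb}(2).

Each $\La_e$ is connected and has an edge. For $e\ne e'$, both $\La_e$ and $\La_{e'}$ contain the link of the edge $ee'$ in $L(t(ee')^{-1})$, which is non-empty. So $\La$ is connected.

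If $\max(t)=\{e\}$, then $\La$ is a vertex link of $L(te^{-1})$, and it has at most $24m^2$ vertices by lemma \ref{lem-comb}(4). Otherwise each $e\in\max(t)$ is old in $E(te^{-1})$. Then each $\La_e$ has at most $8m^2$ vertices, and the same bound follows.

Finally, the degree of $x$ in $\La_e$ is the number of triangles of $L(te^{-1})$ containing the edge $ex$, which is at most $2m$. A vertex $x$ lies in at most two of the $\La_e$, since $L(t\max(t)^{-1})$ has dimension $2$. If it lies in $\La_e$ and in $\La_{e'}$, then $e$ and $x$ are both old in $E(te^{-1})$. So $x$ has degree $m$ in $\La_e$, and likewise in $\La_{e'}$. In all cases, its degree in $\La$ is at most $2m$.
\end{proof}

We can therefore form $\LL(\La)$. To its vertices $z$ outside $\La$, assign distinct integers $n(z)$ as required in (d). This is possible by the choice of $N$, since there are at most seven prefixes $u$ to consider. Set $\nu(z)=(n(z),n(\max(t)))$, and let $S(z)$ be the set of names of the neighbours of $z$ in $\LL(\La)$. Note that $n(z)$ appears in no letter of $\La$ or of $\max(t)$, because these letters lie in the sets $E(te^{-1})$.

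By lemma \ref{lem-names}, the names of the vertices of $\LL(\La)$ are distinct and form a coherent set. So each $z$ defines a letter. Let $E(t)$ consist of these letters and of the vertices of $\La$. The graph induced by $\Si$ on $E(t)$ is exactly the $1$-skeleton of $\LL(\La)$. For $e\in\max(t)$, we have $\nu(z)\notin S(e)$ by the choice of $n(z)$, and $\nu(e)\notin S(z)$ by coherence. So the letters $z$ are new and $\La(t)=\La$. Conditions (a) to (e) now hold for $t$.

We make the choices above (spanning tree, orientations and integers) by a fixed rule. Setting $D(t)=(\max(t),E(t))$, we then have:
\begin{equation}\label{equ-local}
D(t)\text{ depends only on }\max(t)\text{ and the }D(t\si^{-1}),\ \emptyset\ne\si\subset\max(t).
\end{equation}

\subsection{End of the proof of proposition \ref{prop-cone}}

Two comparable events of a trace have nested pasts. If two events of a trace of $T$ are incomparable, then their letters are adjacent and lie in $E(u)$, where $u$ is the union of their pasts. So (e) shows that $T$ is ordered. In the same way, an antichain of events gives a simplex of some $L(u)$, so it has at most three elements.

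It remains to prove regularity. Fix $t\in T$. Call $(v,w)$ a {\bf pair} if $v$ is a suffix of $t$, $v\perp w$ and $tw\in T$. Its level is $|w|-|v|$, and its value is $D(tv^{-1}w)$. This makes sense because $tv^{-1}w$ is a prefix of $tw$.

In a pair, $|v|\le3$ or $|w|\le3$. Otherwise each of $v$ and $w$ contains two comparable events, and the two upper events have non-nested pasts in $tw$. Hence the pairs of levels $-2$, $-1$ and $0$ satisfy $|v|,|w|\le5$. As $t$ varies, there are only finitely many possibilities for the list of these pairs with their values.

We show by induction that this list determines the pairs of every level $l\ge1$ and their values. First, $(v,w'e)$ is a pair if and only if $(v,w')$ is a pair, $e\perp v$ and $e\in E(tv^{-1}w')$; this follows from (\ref{equ-diamond}). In that case, set $w=w'e$ and $u=tv^{-1}w$. The value of $(v,w')$ determines $\max(u)$. Let $\si$ be a non-empty subset of $\max(u)$, and set $\si_1=\si\cap\max(w)$ and $\si_2=\si\setminus\si_1$. Then $(\si_2v,w\si_1^{-1})$ is a pair of level $l-|\si|\ge-2$, and its value is $D(u\si^{-1})$. By (\ref{equ-local}), these values determine $D(u)$.

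In particular, the list determines $t^{-1}T$, which is the set of all $w$ such that $(1,w)$ is a pair. So $T$ is regular. \qed

\section{Applications to the zero-in-the-spectrum conjecture}\label{sec-applications}

In this section, we combine the previous constructions to prove our main result.

\begin{theorem}\label{thm-main}
For every $p_0$ in $(1,2]$, there is a compact nonpositively curved cube complex $Y$ of dimension $3$, with universal cover $X$ and fundamental group $\Ga$, such that:
\begin{enumerate}
\item $\Ga$ is hyperbolic;
\item for every $p$ in $[p_0,p_0']$, the complex $\ell^pC_*(X)$ has a bounded equivariant contraction, so the $\ell^p$-homology and the $\ell^p$-cohomology of $\Ga$ vanish in all degrees;
\item the complex $C^*_{r}(\Ga)\otimes_{\C[\Ga]}C_*(X)$ is contractible;
\item $H^k(\Ga,\pi)=0$ for every $k\geq0$ and every $\ell^{p_0'}$-integrable unitary representation $\pi$.
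\end{enumerate}
\end{theorem}

Choose $m$ so large that
$$\theta=\frac{3(31m)^{1/p_0}}m<1.$$
For $p_0=2$, one can take $m=280$. Let $T$ be the cone of proposition \ref{prop-cone} and set $Y=Y_T$. By theorem \ref{thm-folding}, this is a compact nonpositively curved cube complex of dimension $3$.

\subsection{Hyperbolicity}

\begin{lemma}\label{lem-square}
In a vertex link of $Y$, no induced $4$-cycle has two adjacent descending vertices.
\end{lemma}

\begin{proof}
Let $x,y,z,z'$ be an induced $4$-cycle in the link of $q(t)$, with $x$ and $y$ descending. Recall that an ascending vertex with letter $e$ is adjacent to a descending vertex $x$ if and only if $e\sim x$. This holds if and only if the last occurrence of $e$ in $t$ is outside $b(t,x)$.

If $z$ and $z'$ are both descending, the cycle lies in $L(t)$, contrary to lemma \ref{lem-comb}(1). If both are ascending, then $b(t,x)$ and $b(t,y)$ are not nested, contrary to condition (e). By symmetry, we may thus assume that $z$ is ascending, with letter $e$, and that $z'$ is descending. The last occurrence of $e$ lies in $b=b(t,x)$, but not in $b(t,y)$ or $b(t,z')$. By (e), these two prefixes are strictly contained in $b$. So the new vertex $x$ of $L(b)$ has two non-adjacent old neighbours, contrary to lemma \ref{lem-comb}(2).
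\end{proof}

\begin{proposition}\label{prop-hyperbolic}
The group $\Ga$ is hyperbolic.
\end{proposition}

\begin{proof}
Let $v$ and $v'$ be vertices of $X$. Order the hyperplanes separating them by nesting, starting from $v$. Two of them are incomparable exactly when they cross, so antichains have at most three elements. The vertices on geodesics from $v$ to $v'$ correspond to the downward closed sets of this poset. Consider two such sets $J$ and $J'$ of the same cardinality. Every element of $H=J\setminus J'$ is incomparable with every element of $H'=J'\setminus J$.

Suppose that $|H|=|H'|\ge7$. Then $H$ is not a union of two antichains, so it contains three consecutive elements $g_1<g_2<g_3$. All edges dual to $g_2$ descend from the same side of $g_2$. If they descend away from $v$, set $(g,g')=(g_1,g_2)$; otherwise set $(g,g')=(g_2,g_3)$. Let $K$ be the set of elements of $H$ strictly below $g'$. Define a pair of elements of $H'$ and a subset $K'$ of $H'$ in the same way.

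At the vertex $(J\cap J')\cup K\cup K'$, there are edges dual to $g$ and to $g'$. They do not span a square, and the one dual to $g_2$ is descending. The same holds for the pair chosen in $H'$. These four edges form an induced $4$-cycle in the link with two adjacent descending vertices, contrary to lemma \ref{lem-square}.

Hence $|H|=|H'|\le6$, and two combinatorial geodesics with the same endpoints stay within distance $12$ of each other. Any three vertices of $X$ have a median. Comparing each side of a geodesic triangle with a geodesic through the median shows that triangles are uniformly thin.
\end{proof}

\subsection{Proof of theorem \ref{thm-main}}

Point (1) is proposition \ref{prop-hyperbolic}. For a vertex $v$ of $X$ above $q(t)$, write $L(v)=L(t)$ and $\La(v)=\La(t)$. These depend only on $q(t)$. The complex $C_*(X)$ has a basis of cubes $(v,\si)$, where $\si$ is an oriented simplex of $L(v)$, possibly empty. Thus $C_*(X)=\bigoplus_v\widetilde C_{*-1}(L(v))$. The cubical boundary is $\partial=A-d$, where $d$ is the sum of the simplicial boundaries and
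$$A(v,[e_1,\ldots,e_j])=\sum_{i=1}^j(-1)^{i-1}\,(ve_i,[e_1,\ldots,\widehat{e_i},\ldots,e_j]).$$
Since $d$ preserves the height of $v$ and $A$ lowers it by one, the identity $\partial^2=0$ gives $A^2=0$ and $dA=-Ad$.

For each state $q\neq q(1)$, choose a contraction of $\widetilde C_*(L(q))$ as in lemma \ref{lem-contraction}. For the triangle $L(1)$, choose any contraction. Their sum is an equivariant map $h$ on $C_*(X)$ with $dh+hd=1$. Set $F=hA$. Then
\begin{equation}\label{equ-conjugate}
d(1-F)=d-A+hdA=d-A-hAd=(1-F)(d-A).
\end{equation}
So in any completion in which $1-F$ is invertible, the map $-(1-F)^{-1}h(1-F)$ is a contraction for $\partial$.

We estimate the powers of $F$ in the cone. Let $C_*(T)=\bigoplus_{t\in T}\widetilde C_{*-1}(L(t))$, with operators $A$, $h$ and $F$ defined by the same formulas. There, each column of $A$ has at most three non-zero entries, equal to $\pm1$. The same holds for each row, since $(t,\si)$ can only appear in the image of $(te^{-1},\si\cup e)$ with $e\in\max(t)$. Hence $A$ has norm at most $3$ on $\ell^{p_0}$.

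The letters of $\si\setminus e$ are adjacent to $e$, so they are old in $E(te)$. The image of $A$ therefore lies in $\bigoplus_{t\ne1}\widetilde C_{*-1}(\La(t))$. By lemma \ref{lem-contraction}, the operator $F$ has norm at most $\theta$ on $C_*(T)$, for the $\ell^{p_0}$-norm.

Let $v$ lie above $q(t)$. By theorem \ref{thm-folding}(2), the map $(tw,\si)\mapsto(vw,\si)$ is injective. It commutes with $F$. We deduce that in $X$,
$$\|F^n(v,\si)\|_{p_0}\le\theta^n$$
for every cube $(v,\si)$ and every $n$.

Consequently, the entries of the finite matrix $F^n$ over $\C[\Ga]$ have $\ell^{p_0}$-norm at most $\theta^n$. They are supported in a ball of radius $Cn$, for some constant $C$. By propositions \ref{prop-hyperbolic} and \ref{prop-rd}, there is a constant $C'$ such that $F^n$ has norm at most $C'Q(Cn)\theta^n$ on $\ell^pC_*(X)$, for every $p$ in $[p_0,p_0']$. So $\sum_nF^n$ converges in operator norm, and $1-F$ is invertible. By (\ref{equ-conjugate}), the complex $\ell^pC_*(X)$ has a bounded equivariant contraction. Since $[p_0,p_0']$ is stable under $p\mapsto p'$, transposition gives the vanishing of the cohomology. This proves (2).

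By proposition \ref{prop-rd} again, the same series converges when its entries are viewed in $C^*_r(\Ga)$, or are represented by an $\ell^{p_0'}$-integrable representation. As $C_*(X)$ is a finite free resolution of the trivial module, this proves (3) and (4). \qed

\subsection{Consequences for groups and manifolds}

\begin{corollary}
There is a hyperbolic group $\Ga$ with a finite classifying space $Y$ such that
\begin{itemize}
\item $\Ga$ embeds in $GL_n(\Z)$ for some $n$;
\item $\Ga$ satisfies the Baum-Connes conjecture with coefficients;
\item every reduced crossed product by $\Ga$ has the persistence approximation property;
\item zero is not in the spectrum of the Laplacian on the universal cover of $Y$, in any degree.
\end{itemize}
\end{corollary}

\begin{proof}
Take $Y$ as in theorem \ref{thm-main}. A compact nonpositively curved cube complex with hyperbolic fundamental group is virtually special \cite{agol}, so its fundamental group is linear over $\Z$ \cite{hw}. The second point holds for every hyperbolic group \cite{laff}. Together with the finiteness of $Y$, it implies the third by \cite[Theorem 3.1]{oy}. The last point is the case $p=2$ of theorem \ref{thm-main}.
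\end{proof}

Thickening $Y$ as in \cite{fw} gives closed manifolds.

\begin{corollary}
Let $p_0$ be in $(1,2]$ and let $n\ge6$. There is a closed smooth $n$-manifold with hyperbolic fundamental group whose universal cover is $(n-4)$-connected and has no $\ell^p$-homology, in any degree, for any $p$ in $[p_0,p_0']$.
\end{corollary}

\begin{proof}
Embed a triangulation of $Y$ in $\R^{n+1}$, and let $W$ be a smooth regular neighbourhood. By general position, the inclusion $\partial W\to W$ is $(n-3)$-connected. So $\partial W$ has fundamental group $\Ga$ and $(n-4)$-connected universal cover. By theorem \ref{thm-main}, the homology and the cohomology of $W$ with coefficients in $\ell^p(\Ga)$ vanish. By Poincar\'e-Lefschetz duality, so does the homology of $(W,\partial W)$. The exact sequence of the pair gives the result for $\partial W$.
\end{proof}

\end{document}
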